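\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{geometry}

\title{Finitely Presented Interval and Rectangle Exchange Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Conjecture}[theorem]{Conjecture}

\def\co{\colon\thinspace}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\maketitle

\begin{abstract}
\noindent Let $\E_d$ denote the group of rectangle exchange transformations of $[0,1)^d$, so that $\E=\E_1$ is the group of interval exchanges. A finitely presented group has an interval exchange action whose image is not virtually abelian if and only if it is large, meaning that a subgroup of finite index maps onto a non-abelian free group. The same condition characterizes the finitely presented groups having an action in some $\E_d$ whose image is not virtually solvable. In particular, the finitely presented subgroups of every $\E_d$ satisfy the Tits alternative.
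\end{abstract}

\section{Introduction}

An interval exchange transformation cuts $[0,1)$ into finitely many half-open intervals and reassembles them by translations. A rectangle exchange transformation does the same to the cube $[0,1)^d$, with \emph{boxes} $\prod_i [a_i,b_i)$ in place of intervals. These maps form groups $\E$ and $\E_d$, with $\E_1=\E$; see {\bf\cite{CL}} for the case $d\geq 2$. An interval or rectangle exchange \emph{action} of a group $\Gamma$ is a homomorphism from $\Gamma$ to $\E$ or $\E_d$.

Novak {\bf\cite{Novak10}} classified the continuous interval exchange actions of $\mathbb{R}$, and asked which algebraic properties of a group obstruct its actions in general. Several obstructions are known. Cyclic subgroups of $\E$ are undistorted {\bf\cite{Novak09}}. Dahmani, Fujiwara and Guirardel showed that $\E$ has no infinite Kazhdan subgroup, that its finitely presented subgroups are residually finite {\bf\cite{DFG13}}, and that its finitely generated torsion-free solvable subgroups are virtually abelian {\bf\cite{DFG20}}. Cornulier {\bf\cite{Cornulier21}} excluded infinite finitely generated groups with Property FW. The goal of this paper is to determine exactly which finitely presented groups have an action whose image is not virtually abelian.

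The subject has been guided by three questions recorded in {\bf\cite{Novak10}}:
\begin{itemize}
\item[(1)] Katok's question, whether a non-abelian free group embeds in $\E$;
\item[(2)] Grigorchuk's question, whether a group of intermediate growth does;
\item[(3)] Navas's question, whether solvable subgroups must be virtually abelian.
\end{itemize}
Concerning (1), topologically generic pairs with admissible permutations do not generate a free group {\bf\cite{DFG13}}, and Gou\"ezel {\bf\cite{Gouezel}} recently proved the same for Lebesgue almost every pair. Subgroups whose translation lengths generate a subgroup of $\mathbb{R}/\Z$ of rank at most two are amenable {\bf\cite{JMMS}}. The answer to (3) is negative, since lamplighter groups embed in $\E$ {\bf\cite{DFG20}}. Further examples are given in {\bf\cite{GL}}.

To introduce the results, consider the following source of complicated actions. A group is \emph{large} if some subgroup of finite index maps onto a non-abelian free group. There is a two-generated subgroup $G<\E$ that contains a copy of every finite group {\bf\cite{DFG13}}. If $\Gamma$ is large, then a subgroup of some finite index $n$ maps onto $G$. The induced action of $\Gamma$ on $n$ copies of $[0,1)$ becomes, after rescaling, an interval exchange action. Its image has a subgroup that maps onto $G$, so the image is not virtually solvable.

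The main result is that no other finitely presented group has such an action.

\begin{theorem}\label{main}
For a finitely presented group $\Gamma$, the following are equivalent:
\begin{itemize}
\item[(a)] $\Gamma$ is large;
\item[(b)] $\Gamma$ has an interval exchange action whose image is not virtually abelian;
\item[(c)] for some $d\geq1$, $\Gamma$ has an action in $\E_d$ whose image is not virtually solvable.
\end{itemize}
\end{theorem}

The lamplighter groups show that finite presentability cannot be weakened to finite generation. Theorem~\ref{main} will follow from a statement that is uniform over all actions of bounded complexity. Recall that the \emph{virtual first Betti number} of $\Gamma$ is the supremum of $\dim H^1(H;\mathbb{Q})$ over the subgroups $H$ of finite index.

\begin{theorem}\label{uniform}
Let $\Gamma$ be a finitely presented group that is not large, let $S$ be a finite generating set, and let $m,d\geq 1$. There is a subgroup $\Gamma_0$ of finite index with the following property. If $\rho\co\Gamma\to\E_d$ is an action in which each $\rho(s)$, $s\in S$, is defined by at most $m$ boxes, then $\rho(\Gamma_0)$ is solvable of derived length at most $2d-1$. If $\Gamma$ has finite virtual first Betti number, then $\Gamma_0$ can be chosen so that $\rho(\Gamma_0)$ is abelian.
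\end{theorem}

Theorem~\ref{uniform} has content even for finite images. With $d=1$ it is an analogue of Jordan's theorem on finite linear groups, for permutations of $\{1,\ldots,q\}$ that translate at most $m$ blocks: the index of the abelian subgroup does not depend on $q$.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] A finitely presented subgroup of $\E$ is virtually abelian or large. A finitely presented subgroup of $\E_d$ is virtually solvable or large.
\item[(b)] The group $\E$ contains a non-abelian free group if and only if it contains a finitely presented group that is not virtually abelian.
\item[(c)] If a finitely generated subgroup of $\E$ is not virtually abelian, then every finitely presented group mapping onto it is large.
\item[(d)] If $\Gamma$ is finitely presented and no subgroup of finite index maps onto $\Z$, then every action of $\Gamma$ in $\E_d$ has finite image, of order bounded in terms of $\Gamma$, $S$, $m$ and $d$.
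\end{itemize}
\end{corollary}

Thus every finitely presented amenable subgroup of $\E$ is virtually abelian. For finitely presented groups, this answers (2) negatively and (3) affirmatively. Question (1) is not decided here, but by part (b) it is the only obstacle to a complete list of the finitely presented subgroups of $\E$ being the virtually abelian ones.

In every dimension, $\E_d$ contains no finitely presented group that is infinite and periodic, or that has intermediate growth, and it does not contain Thompson's group $F$. Its polycyclic subgroups are virtually abelian. So are its finitely presented metabelian subgroups, since these have finite virtual first Betti number {\bf\cite{BK}}. Finally, no algorithm decides whether a finitely presented group satisfies condition (b) of Theorem~\ref{main}, because none decides largeness {\bf\cite{BW}}.

Free subgroups or largeness of finitely presented covers were known for various particular groups. These include metabelian groups {\bf\cite{BS}}, wreath products {\bf\cite{CK}}, self-similar groups {\bf\cite{BGH}}, and the commutator subgroups of topological full groups of minimal subshifts {\bf\cite{BO}}.

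The proof treats finite approximations of an action as if they were normal surfaces. The approximations are obtained by making the lengths rational, as in the proof of residual finiteness in {\bf\cite{DFG13}}. Addition of length vectors is then realized by cutting and pasting finite covers of a presentation complex, and finitely many covers generate all the others. This is adapted from Haken's theory {\bf\cite{Haken}}, and the treatment of trivial pieces follows the idea of the disc exchanges in {\bf\cite{JO}}. The cuts are made along tracks in the sense of Dunwoody {\bf\cite{Dunwoody}}. Largeness is detected by the dual graph of a track in a finite cover, as in {\bf\cite{Lubotzky}}.

For $d\geq 2$ the argument does not give the following statement, except when the virtual first Betti number is finite.

\begin{Conjecture}
If a finitely presented group is not large, then each of its actions in $\E_d$ has virtually abelian image.
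\end{Conjecture}

\section{Coordinates and Finite Models of an Action}

Throughout, $\Gamma$ is finitely presented. By subdividing relators, choose a finite presentation in which every relator has length three. A composition of maps defined by $m$ and $m'$ boxes is defined by at most $mm'$ boxes. It is therefore enough to prove Theorem~\ref{uniform} for the generating set $S$ of this presentation.

Let $K$ be the presentation complex. It has one vertex, an edge for each $s\in S$, and a triangle for each relator. Each cell is regarded as an affine simplex, and the vertices of this simplex are the \emph{corners} of the cell. For a finite $\Gamma$--set $X$, let $K_X$ be the covering of $K$ with vertex set $X$ in which the edge over $s$ starting at $x$ ends at $sx$. Paths are composed from right to left. Every finite covering of $K$, connected or not, has this form. A normal subgroup of $\Gamma$ is said to \emph{act trivially} on $K_X$ if it acts trivially on $X$. Equivalently, it lies in the fundamental group of every component.

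Fix an action $\rho\co\Gamma\to\E_d$. A \emph{band} over a cell $c$ of $K$ assigns a box to each corner of $c$, in such a way that, for each edge $s$ of $c$, the map $\rho(s)$ translates the box at the initial corner onto the box at the terminal corner. Choose finitely many bands with the following properties.
\begin{itemize}
\item[(B1)] Over the vertex, the only chosen band is the whole cube. At each corner of each cell, the boxes of the chosen bands over that cell partition the cube.
\item[(B2)] The restriction of a chosen band over a triangle to one of its sides is contained in a chosen band over that side.
\end{itemize}
Over an edge $s$, take the boxes defining $\rho(s)$ together with their images. Over a triangle, partition the cube according to the edge bands through which a point passes on its way around the triangle. The pieces are intersections of translates of boxes, so they are boxes. They return to themselves because $\rho$ kills the relator.

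Let $P_i\subset[0,1]$ be the finite set of endpoints of the $i$th sides of all boxes in the chosen bands. Let $V_i$ be the set of nondecreasing functions $f_i\co P_i\to\Z$ such that $f_i(0)=0$ and
\begin{equation}\label{matching}
f_i(a)-f_i(b)=f_i(a')-f_i(b')\quad\text{whenever } a,b,a',b'\in P_i \text{ and } a-b=a'-b'.
\end{equation}
In terms of the increments of $f_i$, this is the set of nonnegative integer solutions of a finite homogeneous system of integer linear equations. By Gordan's lemma, $V_i$ is a finitely generated monoid under addition.

For $f=(f_1,\ldots,f_d)\in\prod V_i$ and a box $R=\prod[a_i,b_i)$ with $a_i,b_i\in P_i$, put
\[ R_f=\Z^d\cap\prod_{i=1}^d\,[f_i(a_i),f_i(b_i)). \]
This set may be empty. When $R$ is the whole cube, it is denoted by $X_f$.

\begin{lemma}\label{models}
There is an action of $\Gamma$ on $X_f$ in which $s\in S$ translates $R_f$ onto $R'_f$ for each chosen band $(R,R')$ over $s$.
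\end{lemma}

\noindent\emph{Proof}: The sets $P_i$ divide the cube into a grid, and each box under consideration is a union of grid boxes. Hence $R\mapsto R_f$ turns a partition of the cube into a partition of $X_f$. If $R'=R+v$, then \eqref{matching} shows that $R'_f=R_f+v_f$ for a vector $v_f$ depending only on $v$ and $f$. By (B1), each $s$ therefore defines a permutation of $X_f$.

Let $R$ be a box of a chosen band over a triangle. By (B2), the three letters of the relator translate $R_f$ to the sets given by the other two boxes of the band, and then back to itself. Their product is the identity on $R_f$, and these sets cover $X_f$. \ $\square$\\

The $\Gamma$--sets $X_f$ are the \emph{finite models} of $\rho$. Together they detect every element that $\rho$ does.

\begin{lemma}\label{detect}
If $\rho(\gamma)$ is not the identity, then $\gamma$ acts nontrivially on some $X_f$.
\end{lemma}

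\noindent\emph{Proof}: Write $\gamma=s_n\cdots s_1$ with $s_k\in S\cup S^{-1}$, and take a point moved by $\rho(\gamma)$. Let $R^0$ be the set of points that pass through the same edge bands as this point when the letters are applied. The sets $R^k=\rho(s_k\cdots s_1)R^0$ are boxes, they are translates of one another, and $R^n\neq R^0$. The endpoints of their $i$th sides lie in the subgroup $\Lambda_i<\mathbb{R}$ generated by $P_i$.

The group $\Lambda_i$ is free abelian of finite rank. Move the elements of a basis to nearby rational numbers and clear denominators. This gives a homomorphism $g_i\co\Lambda_i\to\Z$ that is strictly increasing on the finite set consisting of $P_i$ and the above endpoints. Its restriction $f_i$ to $P_i$ lies in $V_i$. Applying the $g_i$ to the endpoints of $R^k$ gives a nonempty box $R^k_g\subseteq X_f$. The letter $s_k$ translates $R^{k-1}_g$ onto $R^k_g$, and $R^n_g\neq R^0_g$. \ $\square$\\

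We next describe what addition in $V_i$ does to the finite models. A \emph{track} in a finite covering $Z\to K$ is a connected finite graph $t$, possibly a point, together with an open embedding of $t\times(-1,1)$ in $Z$. The image is the \emph{collar}, which may be shrunk when necessary, and $t$ is identified with $t\times\{0\}$. The composite map $t\times(-1,1)\to K$ is the \emph{type} of the track. Two tracks of the same type are \emph{twins}.

Suppose that $t$ and $t'$ are disjoint twins in $Z$. Cut $Z$ along both, and glue the negative half of each collar to the positive half of the other. The result is again a finite covering of $K$, and it contains two tracks of the same type as $t$. It is said to be obtained by \emph{exchanging} $t$ and $t'$. Tracks disjoint from $t$ and $t'$ survive the exchange with their types unchanged.

\begin{proposition}\label{sum}
Suppose that $f,f',f''\in\prod V_j$ agree except in the $i$th coordinate, where $f''_i=f_i+f'_i$. Then there are pairwise disjoint tracks $t_1,\ldots,t_n$ in $K_{X_f}$ and pairwise disjoint twins $t'_1,\ldots,t'_n$ in $K_{X_{f'}}$ such that exchanging $t_j$ with $t'_j$ for every $j$ turns $K_{X_f}\sqcup K_{X_{f'}}$ into $K_{X_{f''}}$.
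\end{proposition}

\noindent\emph{Proof}: Take $i=1$, and write $X,X',X''$ for the three models. A cell of $K_X$ over a cell $c$ of $K$ is specified by a chosen band over $c$ and a point of $R_f$, where $R$ is the box of this band at some corner. Fix the band and the last $d-1$ coordinates of the point, and let the first coordinate vary. The resulting set of cells will be called a \emph{stack}. It is linearly ordered by the first coordinate. Since $f,f',f''$ agree in the other coordinates, the stacks of the three coverings are indexed by the same set, and we speak of the same stack in each.

If $[a,b)$ is the first side of $R$, then the stack has $f_1(b)-f_1(a)$ cells in $K_X$. The faces of these cells over a given face of $c$ form a block of consecutive cells in a stack over that face. Let $[a',b')\supseteq[a,b)$ be the first side of the box belonging to this second stack, at the same corner. Then exactly $f_1(a)-f_1(a')$ of its cells lie below the block. Each of these two numbers for $X''$ is the sum of the corresponding numbers for $X$ and $X'$.

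Now give each point of $X\sqcup X'$ a \emph{height}. If $p<q$ are consecutive elements of $P_1$, a point of $X$ with first coordinate in $[f_1(p),f_1(q))$ receives a height in $(p,q)$. The same rule, with $f'_1$, applies to $X'$. On each of the two sets, let the height be a strictly increasing function of the first coordinate, and use no value for both. To define a height function on a cell in a stack, subtract from the height of each corner the left endpoint of the first side of the box at that corner, and extend affinely. Two observations follow.
\begin{itemize}
\item[(i)] Two cells of $K_X$ in the same stack have different heights over every point of $c$, since they are ordered in the same way at all corners. The same holds in $K_{X'}$.
\item[(ii)] Over a face of $c$, the heights of all cells of a stack in $K_X\sqcup K_{X'}$ differ from the heights of their faces by one constant. A cell of the stack over that face which is not in the block has, at every point, a height strictly below or strictly above all heights in the block. Which of these occurs is determined by whether its first coordinate is below or above the block.
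\end{itemize}
The last part of (ii) holds because, at each corner, the height of such a cell lies outside the interval $[a,b)$, and on the same side of it.

In the fiber product $K_X\times_K K_{X'}$, let $T$ be the set of pairs of points that lie in open cells of the same stack and have equal heights. It contains no vertex. If a pair of edges meets $T$, then by (ii) every adjacent pair of triangles lies in a common stack. The open cells meeting $T$ therefore form an open set. On this set the height in $K_X$ minus the height in $K_{X'}$ is a continuous function, which is affine on each cell and nonzero at its corners. Its zero set $T$ is thus a finite graph, and the set where its absolute value is less than a small $\epsilon$ is a product $T\times(-\epsilon,\epsilon)$.

By (i), both projections of the fiber product are injective on $T$. They are local homeomorphisms and $T$ is compact, so they embed a smaller product neighborhood of $T$. The images of the components of $T$ are the required tracks $t_j$ and $t'_j$.

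It remains to identify the result of the exchanges. Over a point $z$ of an open cell of $K$, list the cells of a stack of $K_X\sqcup K_{X'}$ in order of their heights at $z$. By (i), a tie involves just two cells, one from each covering, and the ties are exactly the points of $T$. When the $k$th cell on the list is not tied, match its point over $z$ with the point over $z$ in the $k$th cell of the same stack of $K_{X''}$. By (ii) and the additivity of the two numbers above, this matching is compatible with passing to faces. It is therefore a homeomorphism over $K$ from the complement of the tracks onto the complement of two copies of $T$ in $K_{X''}$.

On crossing $T$, the two tied cells change places on the list. Of the two corresponding sheets of $K_{X''}$, the lower one follows $K_X$ on the negative side and $K_{X'}$ on the positive side. The upper one does the opposite. This is the exchange. \ $\square$

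\section{Tracks in Finite Covers}

In this section $\Gamma$ is assumed not to be large. For a subgroup $E\leq\Gamma$, let
\[ \overline{E}=\bigcap_L EL, \]
where $L$ runs over the normal subgroups of finite index. Any subgroup of finite index that contains $E$ also contains $\overline{E}$.

Let $t$ be a track in a connected finite covering $Z$. Choose a base point on $t$, and identify $\Gamma$ with the fundamental group of $K$ at its image. For a connected subspace $C$ containing the base point, write $\Gamma(C)$ for the image of $\pi_1(C)$ in $\Gamma$. Then $\Gamma(Z)$ has finite index, and up to conjugacy $\Gamma(t)$ depends only on the type of $t$.

If $t$ separates $Z$, the closures of the two components of $Z\setminus t$ are its positive and negative \emph{sides}. A side $C$ is a \emph{cap} if $\Gamma(C)\leq\overline{\Gamma(t)}$. Equivalently, $\Gamma(C)$ and $\Gamma(t)$ have the same image in every finite quotient of $\Gamma$. For a track in a disconnected covering, these terms refer to the component containing it. Let $D_\infty=\Z/2*\Z/2$.

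\begin{lemma}\label{dichotomy}
The types of tracks can be divided into two classes, called \emph{capped} and \emph{fibered}, so that the following holds for every track $t$ in a connected finite covering $Z$.
\begin{itemize}
\item[(a)] If $t$ is capped, then it separates $Z$ and at least one of its sides is a cap.
\item[(b)] If $t$ is fibered, then there is an epimorphism $\theta$ from $\Gamma(Z)$ onto $\Z$ or $D_\infty$ whose kernel is contained in $\overline{\Gamma(t)}$.
\end{itemize}
\end{lemma}

\noindent\emph{Proof}: Put $H=\Gamma(Z)$ and $E=\Gamma(t)$. Let $L$ be a normal subgroup of finite index in $\Gamma$ that is contained in $H$, and let $K_L\to Z$ be the corresponding regular covering. Form the graph $\mathcal{G}_L$ with an edge for each component of the preimage of $t$, and a vertex for each component of its complement. The group $H$ acts on $\mathcal{G}_L$, transitively on edges, and $EL$ is the stabilizer of an edge.

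Collapsing $K_L$ onto $\mathcal{G}_L$ gives an epimorphism $L\to\pi_1(\mathcal{G}_L)$. Since $\Gamma$ is not large, $\mathcal{G}_L$ has at most one cycle. If it has one, then every edge lies on it, by transitivity. So $\mathcal{G}_L$ is a tree or a circle.

The valences of its vertices are as follows. If $t$ separates $Z$ into sides $C_+$ and $C_-$, put $A_\pm=\Gamma(C_\pm)$. A vertex over $C_\pm$ has valence $[A_\pm L:EL]$. If $t$ does not separate, put $A=\Gamma(Z\setminus t)$, with the base point pushed into the positive half of the collar. Every vertex then has valence $2[AL:EL]$. These numbers do not decrease when $L$ is replaced by a smaller subgroup.

Suppose first that $\mathcal{G}_L$ is a tree for every $L$, and in this case call $t$ capped. A finite tree has a leaf. Hence $t$ separates, and for each $L$ we have $A_+L=EL$ or $A_-L=EL$. If the first equality failed for $L_1$ and the second for $L_2$, both would fail for $L_1\cap L_2$. So one of them holds for every $L$, and the corresponding side is a cap.

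Otherwise some $\mathcal{G}_{L_0}$ is a circle, and we call $t$ fibered. For $L\leq L_0$ the graph $\mathcal{G}_L$ has no leaf, so it is also a circle. The group $EL$ fixes an edge and preserves the two halves of its collar, so it fixes the whole circle. It is thus the kernel of the action of $H$ on $\mathcal{G}_L$. It follows that $\overline{E}$ is a normal subgroup of $H$.

If $t$ does not separate, then $AL=EL$ for all $L\leq L_0$, so $A\leq\overline{E}$. The intersection number with $t$ is an epimorphism $\theta\co H\to\Z$ whose kernel is the normal closure of $A$. This kernel lies in $\overline{E}$.

If $t$ separates, then $A_\pm\cap EL$ has index two in $A_\pm$ for all $L\leq L_0$. These subgroups form a decreasing family, so they all equal $A_\pm\cap\overline{E}$. By van Kampen's theorem, the quotient of $H$ by the normal closure of $A_+\cap\overline{E}$ and $A_-\cap\overline{E}$ is $\Z/2*\Z/2$. The kernel of this quotient map again lies in $\overline{E}$.

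Finally, $t$ is capped exactly when, for all sufficiently small $L$, a component of its preimage separates $K_L$. Up to a deck transformation of $K_L\to K$, this component is determined by the type of $t$. So the class of $t$ depends only on its type. \ $\square$\\

The next two lemmas show that exchanging capped tracks has no effect.

\begin{lemma}\label{unique}
Let $t\subset Z$ and $t'\subset Z'$ be twins. Suppose that their sides $C$ and $C'$ of the same sign are both caps. Then the identification of $t$ with $t'$ extends to a homeomorphism $C\to C'$ over $K$, compatible with the collars.
\end{lemma}

\noindent\emph{Proof}: We may assume that $Z$ and $Z'$ are connected. The two collar embeddings together define a third twin $t''$ in the fiber product $W=Z\times_K Z'$. The component of $W$ containing $t''$ has fundamental group $\Gamma(Z)\cap\Gamma(Z')$. This group has finite index and contains $\Gamma(t)$, so it contains $\Gamma(C)$. Hence the inclusion $C\to Z$ lifts to an embedding $j\co C\to W$ that carries $t$ to $t''$.

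The set $j(C\setminus t)$ is connected. It is open in $W$, being a section of a covering over an open set. It is closed in $W\setminus t''$, because $j(C)$ is compact. It is therefore the component of $W\setminus t''$ containing the half collar of the given sign. The same description applies to the lift $j'$ of $C'$. So $j(C)=j'(C')$, and $(j')^{-1}j$ is the required homeomorphism. \ $\square$

\begin{lemma}\label{capped}
Exchanging two disjoint capped twins in a finite covering $Z$ gives a covering isomorphic to $Z$.
\end{lemma}

\noindent\emph{Proof}: Call the twins $t$ and $t'$. They have caps of the same sign. If not, then each has exactly one cap, and the two remaining sides have opposite signs. Gluing copies of these two sides along the track gives a connected finite covering in which a capped track has no cap. This contradicts Lemma~\ref{dichotomy}.

Let $C$ and $C'$ be caps of $t$ and $t'$ of the same sign. They are isomorphic by Lemma~\ref{unique}. We claim that they can be chosen disjoint. They are already disjoint if neither contains the track of the other.

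Suppose that $t'\subset C$ but $t\not\subset C'$. Then $C'\subset C\setminus t$. Over the image in $K$ of a point of $t$, the set $C'$ has fewer points than $C$. This contradicts the isomorphism. The symmetric case is impossible for the same reason.

Suppose finally that $t'\subset C$ and $t\subset C'$. The opposite sides $D$ of $t$ and $D'$ of $t'$ are then disjoint, with $D'\subset C$ and $D\subset C'$. In any finite quotient of $\Gamma$, the images of $\Gamma(t')$, $\Gamma(t)$ and $\Gamma(C)$ have the same order. Since $t'\subset D'\subset C$, the images of $\Gamma(t')$ and $\Gamma(D')$ coincide. Thus $D'$ is a cap, and so is $D$ by symmetry. Replacing $C$ and $C'$ by $D$ and $D'$ proves the claim.

The exchange now removes two disjoint caps and glues each in the place of the other. By Lemma~\ref{unique}, this does not change the isomorphism class of the covering. \ $\square$

\begin{proposition}\label{preserve}
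Let $Z''$ be obtained from $Z\sqcup Z'$ by exchanging pairwise disjoint tracks in $Z$ with pairwise disjoint twins in $Z'$. Let $N$ be a normal subgroup of $\Gamma$ that acts trivially on $Z$ and $Z'$. Suppose that $\theta(N)=1$ for every epimorphism $\theta$ from the fundamental group of a component of $Z'$ onto $\Z$ or $D_\infty$. Then $N$ acts trivially on $Z''$.
\end{proposition}

\noindent\emph{Proof}: Perform the exchanges one at a time. It suffices to show that each preserves the property that $N$ acts trivially. For a capped pair this follows from Lemma~\ref{capped}.

For a fibered pair, apply Lemma~\ref{dichotomy}(b) to the twin $t'$ in the original covering $Z'$. It gives $N\leq\ker\theta\leq\overline{\Gamma(t')}$. Since $N$ is normal, it lies in the fundamental group of every connected finite covering that contains a track of this type. After the exchange, each component either contains such a track or is a component of the previous covering. \ $\square$

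\section{Proof of the Classification Theorem}

Proposition~\ref{preserve} makes no assumption on the maps from the fundamental groups of $Z$ to $\Z$ or $D_\infty$. This allows an arbitrary finite model to be built from simple ones, one coordinate at a time.

Fix an action $\rho\co\Gamma\to\E_d$, and choose a finite generating set $B_i$ of each monoid $V_i$. The finitely many $\Gamma$--sets $X_b$ with $b\in\prod B_i$ will be called the \emph{basic models} of $\rho$.

\begin{proposition}\label{chain}
Suppose that $\Gamma$ is not large. Let $N_0\geq N_1\geq\cdots\geq N_d$ be normal subgroups of $\Gamma$ such that
\begin{itemize}
\item[(a)] $N_0$ acts trivially on every basic model of $\rho$;
\item[(b)] for $1\leq i\leq d$, if $H\geq N_{i-1}$ has finite index in $\Gamma$ and $\theta$ is an epimorphism from $H$ onto $\Z$ or $D_\infty$, then $\theta(N_i)=1$.
\end{itemize}
Then $N_d\leq\ker\rho$.
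\end{proposition}

\noindent\emph{Proof}: We show by induction on $i$ that $N_i$ acts trivially on $X_f$ whenever
\[ f\in V_1\times\cdots\times V_i\times B_{i+1}\times\cdots\times B_d. \]
For $i=0$ this is (a). Let $i\geq1$. Fix all coordinates of $f$ except the $i$th, and write $Z(v)$ for the covering $K_{X_f}$ with $f_i=v$.

For $b\in B_i$, the group $N_{i-1}$ acts trivially on $Z(b)$ by the inductive hypothesis. So does its subgroup $N_i$, and by (b) the last hypothesis of Proposition~\ref{preserve} holds with $Z'=Z(b)$ and $N=N_i$. By Proposition~\ref{sum}, $Z(v+b)$ is obtained from $Z(v)\sqcup Z(b)$ by exchanges. Hence, if $N_i$ acts trivially on $Z(v)$, it acts trivially on $Z(v+b)$. Since $Z(0)$ is empty and $B_i$ generates $V_i$, the group $N_i$ acts trivially on every $Z(v)$.

Thus $N_d$ acts trivially on all finite models, and Lemma~\ref{detect} completes the proof. \ $\square$\\

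\noindent\emph{Proof of Theorem~\ref{uniform}}: If each $\rho(s)$ is defined by at most $m$ boxes, then the number of chosen bands and the sizes of the sets $P_i$ are bounded in terms of $m$ and the presentation. Number the elements of each $P_i$ in increasing order. The monoids $V_i$ and the finite models depend only on which equations \eqref{matching} occur, and on the numbers of the endpoints of the boxes in each band. There are finitely many possibilities for these data. Choose the sets $B_i$ once for each possibility. Only finitely many $\Gamma$--sets then occur as basic models, so there is a normal subgroup $N_0$ of finite index that acts trivially on all of them.

For a group $N$, let $N^2$ be the subgroup generated by its squares. Define
\[ N_i=[N_{i-1}^2,N_{i-1}^2],\qquad 1\leq i\leq d. \]
These subgroups are normal in $\Gamma$. The squares in $\Z$ or $D_\infty$ lie in a cyclic subgroup, so condition (b) of Proposition~\ref{chain} holds. Hence $N_d\leq\ker\rho$ for every action under consideration.

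Put $\Gamma_0=N_0^2$. It has finite index because $N_0$ is finitely generated. The quotient $\Gamma_0/N_1$ is abelian, and each $N_{i-1}/N_i$ is metabelian. Therefore $\rho(\Gamma_0)$ is solvable of derived length at most $1+2(d-1)=2d-1$.

Now suppose that $\Gamma$ has finite virtual first Betti number. Choose a normal subgroup $\Gamma_1$ of finite index at which this number is attained. Let $M$ be the intersection of the kernels of all homomorphisms $\Gamma_1\to\mathbb{Q}$. Then $M$ is normal in $\Gamma$. Put $N=N_0\cap M$. We claim that Proposition~\ref{chain} applies to the constant sequence $N,\ldots,N$.

Condition (a) is clear. For (b), let $H\geq N$ have finite index, and let $\theta$ map $H$ onto $\Z$ or $D_\infty$. Some subgroup $H_1\leq H\cap\Gamma_1$ of finite index is mapped by $\theta$ into an infinite cyclic group. The restriction map $H^1(\Gamma_1;\mathbb{Q})\to H^1(H_1;\mathbb{Q})$ is injective, and it is surjective by the choice of $\Gamma_1$. So $\theta|_{H_1}$ extends to a homomorphism $\Gamma_1\to\mathbb{Q}$, and thus vanishes on $N\cap H_1$. It follows that $\theta(N)$ is a finite normal subgroup of $\Z$ or $D_\infty$, and any such subgroup is trivial. This proves the claim.

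Consequently $N\leq\ker\rho$. The subgroup $\Gamma_0=N_0\cap\Gamma_1$ has finite index and satisfies $[\Gamma_0,\Gamma_0]\leq N$, so $\rho(\Gamma_0)$ is abelian. \ $\square$\\

\noindent\emph{Proof of Theorem~\ref{main}}: If $\Gamma$ is large, the induced action described in the introduction has an image that is not virtually solvable. This gives (b) and (c). If $\Gamma$ is not large, then by Theorem~\ref{uniform} every action in $\E_d$ has a virtually solvable image. For $d=1$ the bound on the derived length is one, so the image is virtually abelian. \ $\square$\\

\noindent\emph{Proof of Corollary~\ref{cor}}: Part (a) is Theorem~\ref{main} applied to the inclusion map, and part (c) is the same theorem applied to the given epimorphism. Part (b) follows from (a): a large group contains a non-abelian free group, and a free group of rank two is finitely presented and not virtually abelian.

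In part (d), the group $\Gamma$ is not large and its virtual first Betti number is zero. The subgroup $\Gamma_0$ of Theorem~\ref{uniform} then has finite abelianization and abelian image. The order of $\rho(\Gamma)$ is at most $[\Gamma:\Gamma_0]\cdot|\Gamma_0/[\Gamma_0,\Gamma_0]|$. \ $\square$

\end{document}
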